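# The Lifted TASEP and Other Event-Chain Systems: Convergence to the True Self-Repelling Motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the lifted totally asymmetric simple exclusion process at critical pullback, and event-chain Monte Carlo for one-dimensional chains with a single-well pair potential. The position of the active particle, rescaled by $n^{2/3}$, is proved to converge to the true self-repelling motion of Tóth and Werner. The particle displacements, rescaled by $n^{1/3}$, converge jointly to its local time. This confirms the universality predicted in the physics literature, both in equilibrium and from evenly spaced initial positions. All moments of the position converge as well, which gives the mean square displacement with an explicit constant. The proof represents the dynamics exactly as the contour of a system of coalescing random walks.

## 1 Introduction

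In this paper, we determine the large-scale behaviour of particle systems in which one *active* particle moves to the right and occasionally hands its activity to a neighbour. The basic example is the *lifted TASEP* of Essler and Krauth [8]. Particles occupy sites $\dots<x_{-1}<x_0<x_1<\dots$ of $\mathbb Z$, and a step has two parts.

1. If the site to the right of the active particle is empty, the particle moves there. Otherwise the activity passes to the particle on that site.
2. With probability $\alpha\in(0,1)$, the activity is pulled back from the particle now carrying it to the preceding one.

Write $I_n$ for the active label after $n$ steps, $P_n$ for its position (the *pointer*), and $D_n(i)$ for the displacement of particle $i$. We start from $I_0=0$ and $x_0=0$.

At density $\rho$ the equilibrium drift of the pointer is $1-\alpha/\rho$. We consider the *critical* case $\alpha=\rho$, with two kinds of initial data. In the *equilibrium start*, the sites other than $0$ are occupied independently with probability $\rho$. In a *cold start*, the positions are deterministic and $\sup_i|x_i-i/\rho|<\infty$.

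The lifted TASEP is a lattice version of event-chain Monte Carlo [2, 17], a family of non-reversible sampling algorithms. In one dimension these algorithms are observed to decorrelate much faster than reversible ones when a linear term in the pair potential, the *factor field*, is tuned to the pressure [12]. The condition $\alpha=\rho$ is the lattice form of this tuning.

**Key objectives.** On the basis of simulations, Maggs [13, 14] proposed that tuned event-chain dynamics, including the critical lifted TASEP, is described at large scales by the *true self-repelling motion* (TSRM) of Tóth and Werner [22]. Massoulié, Erignoux, Toninelli and Krauth [16] supported this by relating the lifted TASEP to true self-avoiding walks. Its Bethe ansatz is analysed in [7, 8]. Eberle and Lörler [6] proved bounds on relaxation times for a self-repelling walk related to the harmonic chain. To our knowledge, the predicted scaling limit has not been established. Our aim is to prove it.

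The closest rigorous results concern self-repelling walks. Tóth [20] proved a Ray–Knight theorem for the walk with bond repulsion. Tóth and Vető [21] did so for a continuous-time walk, which is close to the cold-started event chain with a smooth convex potential, and obtained its limit law at independent exponential times. Convergence as a process was shown by Newman and Ravishankar [18] for the lattice model of [22], and by Kosygina and Peterson [11] for Tóth's walk; see also [10]. We take from [20, 21] the idea of attaching an independent process to each bond, and from [11, 18] the idea of recovering the trajectory from its profiles and their merging points.

**Continuous systems.** Consider particles $x_i\in\mathbb R$ with gaps $r_i=x_{i+1}-x_i$ and energy $\sum_iU(r_i)$. The temperature and the factor field are included in $U$. We assume that $U$ has a single well.

**(U)** There are $-\infty\le r_*\le r_0$, with $r_0\in\mathbb R$, such that $U=\infty$ on $(-\infty,r_*)$ and $U$ is $C^1$ and bounded below on $(r_*,\infty)$. Moreover, $U'<0$ on $(r_*,r_0)$, $U'>0$ on $(r_0,\infty)$, and $\int r^2e^{-U(r)}\,dr<\infty$.

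This covers the harmonic chain and, at positive pressure, hard rods and the Lennard-Jones chain. Let $w$ be the probability density proportional to $e^{-U}$, with mean $\mu$ and variance $\sigma^2$.

In the *event chain*, the active particle $i$ moves to the right at unit speed. It hands over to $i-1$ at rate $U'(r_{i-1})^+$. It hands over to $i+1$ at rate $U'(r_i)^-$, and immediately if $r_i$ decreases to $r_*$. In the equilibrium start the gaps are independent with density $w$. In the cold start $x_i=i\mu$, and we then also assume that $w$ has an exponential moment. In both cases the initial spacing matches the factor field. We define $I_t$ and $D_t(i)$ as before.

**Main results.** Let $\mathfrak X$ be the TSRM and $\mathfrak L$ its local time. For a cold start this means the original process of [22], and for the equilibrium start its stationary version; see §2. Convergence is in law, locally uniformly in $t\ge0$ and $y\in\mathbb R$.

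**Theorem 1.1** (see §5). *Consider the lifted TASEP with $\alpha=\rho\in(0,1)$, from the equilibrium start or a cold start, and put $\kappa=((1-\rho)/\rho)^{1/3}$. Then*
$$
\left(\frac{P_{\lfloor nt\rfloor}}{\kappa n^{2/3}},\ \frac{D_{\lfloor nt\rfloor}(\lfloor \rho\kappa n^{2/3}y\rfloor)}{\kappa^2n^{1/3}}\right)\Longrightarrow\big(\mathfrak X_t,\mathfrak L_t(y)\big).
$$
*For each $t$, all moments of the first coordinate converge.*

**Theorem 1.2** (see §5). *Assume* (U). *From either start, the event chain exists for all times, and*
$$
\left(\frac{I_{nt}}{\sigma^{-2/3}n^{2/3}},\ \frac{D_{nt}(\lfloor\sigma^{-2/3}n^{2/3}y\rfloor)}{\sigma^{2/3}n^{1/3}}\right)\Longrightarrow\big(\mathfrak X_t,\mathfrak L_t(y)\big).
$$
*For each $t$, all moments of the first coordinate converge.*

Together with Proposition 2.2, Theorem 1.1 gives
$$
\mathbb E P_n^2\sim K\Big(\frac{1-\rho}{\rho}\Big)^{2/3}n^{4/3},
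$$
where $K=1.598\ldots$ in equilibrium and $K=2.537\ldots$ from a cold start.

**Scope and outlook.** We work on the infinite line with nearest-neighbour interactions. We do not treat a ring of length $L$ at times of order $L^{3/2}$, nor interactions of longer range, for which the bonds are no longer independent. In equilibrium, the proof applies to every system satisfying hypothesis (HEq) of §3.1.

**Organisation.** In §2 we characterise the limit and compute its second moment. In §3 we express both models through independent staircases. In §4 we derive merging estimates for the associated random walks. These are combined with a pathwise bound in §5 to prove the theorems.

## 2 Characterisation of the limit and explicit constants

The TSRM comes with an initial profile $\Lambda_*$. In the cold case $\Lambda_*=0$. In equilibrium $\Lambda_*$ is a two-sided standard Brownian motion with $\Lambda_*(0)=0$.

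For $z=(x,h)$ with $h>\Lambda_*(x)$, define
$$
T(z)=\inf\{t:\Lambda_*(x)+\mathfrak L_t(x)>h\},\qquad \Lambda_z=\Lambda_*+\mathfrak L_{T(z)} .
$$
For other $z$, put $T(z)=0$ and $\Lambda_z=\Lambda_*$. The *outward part* of $\Lambda_z$ is its restriction to $[x,\infty)$ if $x\ge0$, and to $(-\infty,x]$ if $x\le0$. We use the following facts from [19, 22]; see also [4, 15] for non-flat initial profiles.

- **(F1)** The process $\mathfrak X$ is continuous, $\mathfrak X_0=0$, and $\mathfrak L$ is its jointly continuous occupation density. Each $T(z)$ is almost surely finite. Moreover, $\mathfrak X_t$ has the law of $t^{2/3}\mathfrak X_1$.
- **(F2)** The outward parts on the right half-line are Brownian motions started from $h\vee\Lambda_*(x)$. They move independently of each other and of $\Lambda_*$, coalesce when they meet, and follow $\Lambda_*$ after hitting it. The mirror statement holds on the left, and the two half-lines are independent.
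- **(F3)** Given $\Lambda_*$, with $h>\Lambda_*(x)$, the curve $\Lambda_z$ consists of two independent Brownian motions leaving $z$ in opposite directions. They are reflected on $\Lambda_*$ between $x$ and $0$, and absorbed by it elsewhere.

By (F1), $T(z)=\int(\Lambda_z-\Lambda_*)\,dy$, and $\mathfrak X_{T(z)}=x$ when $h>\Lambda_*(x)$. Put $\mathcal D=\mathbb Q\times(\mathbb Q\setminus\{0\})$. During any time interval $\mathfrak L$ increases at some rational point, so $T(\mathcal D)$ is dense in $[0,\infty)$.

**Lemma 2.1.** *Let $(\Lambda_*,(\Lambda_z)_{z\in\mathcal D})$ be any random family of continuous functions on $\mathbb R$ that is totally ordered pointwise. Suppose that $\Lambda_z\ge\Lambda_*$, with equality when $h<\Lambda_*(x)$. If $\Lambda_*$ and the outward parts have the joint law described above, then the whole family has the same law as for the TSRM.*

*Proof.* We recover each curve from $\Lambda_*$ and the outward parts. By symmetry, take $z=(x,h)$ with $x>0$ and $h>\Lambda_*(x)$.

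For rational $y\in[0,x)$ we have $\Lambda_{(y,h')}(x)\ne h$ almost surely. The ordering therefore gives
$$
\Lambda_z(y)=\Lambda_*(y)\vee\sup\{h'\in\mathbb Q\setminus\{0\}:\Lambda_{(y,h')}(x)<h\}.
$$
In particular, $\Lambda_z(0)$ is independent of the outward parts on the left.

For $y<0$ and non-zero rationals $h'<\Lambda_z(0)<h''$, the value $\Lambda_z(y)$ lies between $\Lambda_{(0,h')}(y)$ and $\Lambda_{(0,h'')}(y)$. Given $\Lambda_z(0)$, these bounds differ by at most $h''-h'$ in expectation. Hence they determine $\Lambda_z(y)$. ∎

The law of $\mathfrak X_1$ in the cold case was found by Dumaz and Tóth [5]. We repeat the part of their calculation that we need.

**Proposition 2.2.** *Let $k=6^{1/3}\Gamma(2/3)/\Gamma(1/3)$. In the cold case,*
$$
\mathbb E\mathfrak X_1^2=\frac{k^2+2/k}{\Gamma(7/3)}.
$$
*In equilibrium this value is multiplied by $2^{-2/3}$.*

*Proof.* At an independent exponential time of rate $\lambda$, the occupation formula shows that $\mathfrak X$ has density
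$$
x\mapsto\lambda\int\mathbb E\big[e^{-\lambda T(x,h)};\,h>\Lambda_*(x)\big]\,dh.
$$
Substitute $h-\Lambda_*(x)$ for $h$ and use (F3). In equilibrium, $\Lambda_z-\Lambda_*$ has twice the variance that it has in the cold case. The equilibrium density at rate $\lambda$ thus equals the cold density at rate $\sqrt2\lambda$. Scaling gives the last assertion.

In the cold case, let $H=-\frac12\partial_h^2+h$ on $(0,\infty)$ with Neumann boundary condition, and let $u(h)=\operatorname{Ai}(2^{1/3}h)/\operatorname{Ai}(0)$. By the Feynman–Kac formula, the density for $\lambda=1$ is $\langle u,e^{-|x|H}u\rangle$. From $u''=2hu$ and $u'(0)=-k$ we get
$$
H^{-1}u=-u',\qquad H^{-2}u=(h+1/k)u,\qquad \int_0^\infty u^2\,dh=k^2/2 .
$$
The second moment is therefore $4\langle H^{-1}u,H^{-2}u\rangle=k^2+2/k$. By scaling, it also equals $\Gamma(7/3)\,\mathbb E\mathfrak X_1^2$. ∎

## 3 Towards the scaling limit

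In this section we reveal the randomness of every bond in advance. The dynamics then becomes deterministic, and the label and position of the active particle determine the whole configuration.

### 3.1 Definitions and types of staircase systems

A *staircase* is a pair of strictly increasing sequences $a=(a_j)_{j\in\mathbb Z}$ and $b=(b_j)_{j\in\mathbb Z}$ tending to $\pm\infty$. It defines non-decreasing maps
$$
\Phi(h)=b_j\quad(a_{j-1}<h<a_j),\qquad \Psi(h)=a_j\quad(b_j<h<b_{j+1}).
$$
For $h\notin a$ and $h'\notin b$, the differences $\Phi(h)-h'$ and $h-\Psi(h')$ are non-zero and have the same sign.

Attach a staircase $(a^i,b^i)$, with maps $\Phi_i,\Psi_i$, to each bond $(i,i+1)$, and assume $a^i\cap b^{i-1}=\emptyset$. A point $(i,h)$ is *regular* if $h\notin a^i\cup b^{i-1}$. The *line* through it is the function $\ell:\mathbb Z\to\mathbb R$ given by
$$
\ell(i)=h,\qquad \ell(m+1)=\Phi_m(\ell(m))\quad(m\ge i),\qquad \ell(m)=\Psi_m(\ell(m+1))\quad(m<i).
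$$

Let $\ell_*$ be the line through a regular point $(0,h_*)$. In the *staircase chain*, particle $i$ starts at height $\ell_*(i)$ and particle $0$ is active. The active particle $i$ rises at unit speed. It hands over to $i+1$ on reaching a new point of $a^i$, and to $i-1$ on reaching a new point of $b^{i-1}$.

**Lemma 3.1.** *Lines are totally ordered. Between handovers, the configuration is the line through the active point. If the line $\ell$ through a regular point above $\ell_*$ differs from $\ell_*$ at finitely many labels, then the chain reaches that point at time $\sum_i(\ell(i)-\ell_*(i))$.*

*Proof.* Between their starting labels, the difference of two lines keeps its sign, by the relation between $\Phi$ and $\Psi$. Outside this range their order is preserved by monotonicity.

The line through $(i,h)$ changes only at label $i$ as long as $h$ remains regular. Just before $h$ reaches $a^i_j$, particle $i+1$ is at $b^i_j$. Just after the handover, $\Psi_i$ maps its height to $a^i_j$. Since $\Phi_{i+1}$ is constant near $b^i_j$ and $\Psi_{i-1}$ is constant near $a^i_j$, the configuration is again the line through the active point. Handovers to the left are symmetric.

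Until the given point is reached, the ordering keeps the configuration below $\ell$. This allows only finitely many handovers and a bounded total displacement. The total displacement equals the elapsed time, which proves the last claim. ∎

We use two hypotheses. Throughout, $c$ and $C$ denote positive constants.

**(HEq)** The staircases are i.i.d. Their law is invariant under common translations of $a$ and $b$. We also allow the *lattice case*, where $b\subset\mathbb Z$, $a\subset\mathbb Z+\frac12$, and the translations are integers. The steps
$$
\xi(h)=\Phi(h)-h,\qquad \hat\xi(h)=h-\Psi(h)
$$
both have mean $\mu$ and variance $\sigma^2\in(0,\infty)$, and each has an autocovariance tending to zero. In the lattice case, $\xi$ is considered on $\mathbb Z$ and $\hat\xi$ on $\mathbb Z+\frac12$.

Lines built from such staircases are called *free*. Each half of a free line is a random walk with i.i.d. steps. In the lattice case we start lines at heights in $\mathbb Z+\frac14$, which only shifts the first step by a constant.

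**(HCold)** The line $\ell_*$ is deterministic, with $|\ell_*(i)-i\mu|\le C$. The staircases are coupled, independently over bonds, with staircases satisfying (HEq). There are variables $G_i\ge0$ with $\sup_i\mathbb Ee^{cG_i}<\infty$ and the following property. If $\Phi_i(h)$ differs from its stationary counterpart, then both $h$ and $\Phi_i(h)$ are at most $i\mu+G_i$. The same holds for $\Psi_i$.

Under (HCold), only heights on or above $\ell_*$ are used. The staircases may be extended arbitrarily below it.

### 3.2 The lifted TASEP

Put $y_i=x_i-i$, so that particle $i$ is blocked exactly when $y_i=y_{i+1}$. A blocked step followed by a pullback changes nothing. After deleting such steps, the rule is as follows. A blocked particle hands over to the right. A particle that is not blocked increases $y_i$ by one, and then hands over to the left with probability $\alpha$.

Let the $b^i$ be independent Bernoulli($\alpha$) subsets of $\mathbb Z$. Set $a^i_j=b^i_j+\frac12$ and $h_*=\frac14$, and read $y_i$ as the integer part of the height of particle $i$. For $y\in\mathbb Z$,
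$$
\Phi_i(y)=\min\{m\in b^i:m\ge y\},\qquad \Psi_i(y+\tfrac12)=\max\{m\in b^i:m\le y\}+\tfrac12 .
$$
Thus particle $i$ hands over at height $y+\frac12$ exactly when $y_{i+1}=y$. On reaching $y+1$, it hands over to the left exactly when $y+1\in b^{i-1}$.

The initial gaps $y_{i+1}-y_i$ are independent with law $\alpha(1-\alpha)^m$, $m\ge0$. Given them, the points of $b^i$ above $y_{i+1}$ still form independent Bernoulli sets. Hence the staircase chain is a time change of the equilibrium lifted TASEP with $\rho=\alpha$. Hypothesis (HEq) holds with
$$
\mu=\frac{1-\rho}{\rho},\qquad \sigma^2=\frac{1-\rho}{\rho^2}. \tag{3.1}
$$

For a cold start $(y_i)$, replace $b^i\cap[y_i,y_{i+1}]$ by $\{y_{i+1}\}$ if $i\ge0$, and by $\{y_i\}$ if $i<0$. Then $\lfloor\ell_*(i)\rfloor=y_i$, and the same identification applies. This change affects neither map beyond the first point of $b^i$ above $y_{i+1}$. That point has a geometric tail, so (HCold) holds.

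### 3.3 The continuous event chain

The gap $r_i$ decreases while $i$ is active and increases while $i+1$ is active. Its direction reverses at each handover across the bond, at a rate depending only on $r_i$ and the direction. In its own clock, each gap is therefore an independent zigzag process.

The turning points are $r_0+B_j$ and $r_0-A_j$. These amplitudes are independent, since the gap passes through $r_0$ between them. Their laws are
$$
\mathbb P(B>s)=e^{U(r_0)-U(r_0+s)},\qquad \mathbb P(A>s)=e^{U(r_0)-U(r_0-s)}\mathbf 1_{\{s<r_0-r_*\}},
$$
where $U(r_0)$ is a right limit if $r_0=r_*$. The positions at the handovers form a staircase with
$$
a_j-a_{j-1}=B_j+A_j,\qquad b_j=a_j+r_0-A_j,\qquad b_{j+1}-b_j=A_j+B_{j+1}.
$$

Take $(a_j)$ to be the stationary renewal process with marks $(B_j,A_j)$. The correspondence $a_j\mapsto b_j$ commutes with translations, so $(b_j)$ is the stationary renewal process with marks $(A_j,B_{j+1})$. Both $\xi(h)$ and $\hat\xi(h)$ have density
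$$
\frac{\mathbb P(r_0-A<r<r_0+B)}{\mathbb E(A+B)}=w(r).
$$
Given this value, the future of the staircase is the zigzag started from it, downwards for $\xi$ and upwards for $\hat\xi$. Consequently, the staircase chain is the equilibrium event chain. Since $A+B$ has a density, both renewal processes are mixing, and (HEq) follows.

For the cold start, each zigzag begins at $\mu$, downwards for $i\ge0$ and upwards for $i<0$. We use the standard renewal coupling [1, Ch. VII]. If the step law has a density, and the steps and delays have exponential moments, then two renewal processes can be made to agree from a common renewal onwards. The position of this renewal has an exponential moment. Using the same marks after it gives (HCold).

## 4 Merging estimates for lines

The purpose of this section is to show that lines which are close become equal. This will exclude long excursions of the activity that take almost no time.

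**Proposition 4.1.**

1. *Under* (HEq), *two free lines started at the same label, at distance $d$, fail to merge within $n$ steps in a given direction with probability at most $C(1+d)/\sqrt n$.*
2. *For the cold starts of §3.2 and §3.3, follow a line away from label $0$, beginning at distance $d$ above $\ell_*$. Outside an event of probability $C(1+d)/\sqrt n$, it merges with $\ell_*$ within $n$ steps and stays within $\sqrt n+C$ of it.*

Both parts follow from the next lemma.

**Lemma 4.2.** *Let $Z_m\ge0$ be an adapted process, absorbed at $0$, with deterministic $Z_0$. Suppose that on $\{Z_m>0\}$,*
$$
\mathbb E[Z_{m+1}-Z_m\mid\mathcal F_m]\le C_0e^{-c_0Z_m},\qquad \mathbb P\big(Z_{m+1}\le(Z_m-c_0)^+\mid\mathcal F_m\big)\ge c_0. \tag{4.1}
$$
*Then $\mathbb P(Z_n>0\text{ or }\sup_mZ_m>\sqrt n)\le C(1+Z_0)/\sqrt n$.*

*Proof.* Define a concave function by $f(0)=0$ and
$$
f(h)=K'+\int_0^h\exp(Ke^{-c_0u})\,du\qquad(h>0).
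$$
Its tangent gap $\gamma(h,h')=f(h)+f'(h)(h'-h)-f(h')$ is non-negative. Let $h'\le(h-c_0)^+$. If $h\le c_0$, then $\gamma\ge K'$. If $h>c_0$, then
$$
\gamma\ge\frac{c_0}2\big(f'(h-c_0/2)-f'(h)\big)\ge\frac{c_0}{2}\big(e^{c_0^2/2}-1\big)Ke^{-c_0h}f'(h).
$$
Choose $K$, and then $K'\ge c_0$, so that $c_0\gamma\ge C_0e^{-c_0h}f'(h)$ in both cases. By (4.1), $Y=f(Z)$ is a supermartingale. It satisfies $Z\le Y\le C(1+Z)$. While positive, it drops by at least $c_0$ with conditional probability at least $c_0$.

Let $\tau$ be the exit time of $Y$ from $(0,\sqrt n]$. The same tangent argument shows that $1-e^{-Y/\sqrt n}$ has drift at most $-c/n$ before $\tau$. Hence $\mathbb E\tau\le C\sqrt n\,Y_0$. Markov's inequality for $\tau$ and the maximal inequality for $Y$ complete the proof. ∎

*Proof of Proposition 4.1.* **Free lines.** The distance between the lines is a non-negative martingale. From distance $d$, its increment has the law of $\Delta_d=\xi(d)-\xi(0)$; the other direction is analogous.

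The function $\mathbb E\Delta_d^2$ is continuous and tends to $2\sigma^2$. It is positive for $d>0$, since otherwise $\xi$ would be periodic and its autocovariance would not decay. It is thus bounded below on $d\ge d_0$, for any $d_0>0$. The variables $\Delta_d$ are centred and have uniformly integrable squares. It follows that $\mathbb P(\Delta_d\le-c)\ge c$ for $d\ge d_0$.

For sufficiently small $d_0$ and $d<d_0$, the lines merge in one step with probability at least $\frac12$. Hence (4.1) holds.

**Cold lifted TASEP.** A line moving away from label $0$ follows its free counterpart until it merges with $\ell_*$. It has merged once the free line falls below $i\mu-C$. Apply Lemma 4.2 to the positive part of the distance to this level, stopped at zero. Its drift comes only from the overshoot, and is exponentially small because the steps have geometric tails. The second condition in (4.1) holds because the centred steps are non-degenerate.

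**Cold event chain.** Consider first a line moving to the right. Let $g(h)$ be the gap after the left particle of a bond has moved by $h$. The distance to $\ell_*$ evolves by
$$
h\longmapsto h+g(h)-\mu ,
$$
with an independent copy of $g$ at each bond. By (HCold) and the Cauchy–Schwarz inequality, the drift is at most $Ce^{-ch}$. It remains to prove
$$
\mathbb P\big(g(h)\le\mu-\min(h,c)\big)\ge c\qquad(h>0). \tag{4.2}
$$

For small $h$ this holds because $g(h)=\mu-h$ during the first descent. For large $h$ it holds because the law of $g(h)$ converges to $w$. By compactness, it suffices to show for each $h>0$ that, with positive probability, $g$ stays below $\mu-c_h$ in a neighbourhood of $h$.

If $h<\mu-r_*$, let the first descent last beyond $h$. Suppose now that $h\ge\mu-r_*$. Since $w$ is non-decreasing on $(r_*,r_0)$ and has mass above $r_0$, we have $\mu>(r_*+r_0)/2$. Thus $h\ge|\mu-r_0|$, with equality possible only when $r_*=r_0$.

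Let the first descent end near $\min(\mu,r_0)$, so that its length $s\le h$ is close to $(\mu-r_0)^+$. During the second descent, $g(h)=r_0+B-(h-s)$. This expression is below $\mu$ at $B=0$. Since $B$ has support $[0,\infty)$, the expression lies in $(r_*,\mu)$ with positive probability, and the descent can last long enough. If $h=s$, then $r_*=r_0$, and just before $h$ the gap is close to $r_0<\mu$. This proves (4.2).

For a line moving to the left, descents are replaced by ascents. The first ascent can be arbitrarily long, so the case distinction is not needed. ∎

By Proposition 4.1, the line through any fixed regular point above $\ell_*$ almost surely merges with $\ell_*$ on both sides. Lemma 3.1 then shows that all four chains exist for all times.

## 5 Event chains with independent bonds

This section contains the proofs of Theorems 1.1 and 1.2. We first show that the lines converge, and then recover the trajectory from them. Until the final proof, $I$ and $D$ refer to any of the four staircase chains of §3. The cold configuration of the lifted TASEP may depend on the scaling parameter $N$, provided that $\sup_i|x_i-i/\rho|$ stays bounded.

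### 5.1 Pathwise estimates and convergence of lines

For $z=(x,h)\in\mathcal D$, consider the point
$$
\Big(\lfloor xN\rfloor,\ \big\lfloor\mu\lfloor xN\rfloor+\sigma h\sqrt N\big\rfloor+\tfrac14\Big).
$$
If it lies above $\ell_*$, it is almost surely regular for large $N$, and we let $\ell_z$ be the line through it. Otherwise put $\ell_z=\ell_*$. Define
$$
\Lambda^N_z(y)=\frac{\ell_z(\lfloor yN\rfloor)-\mu\lfloor yN\rfloor}{\sigma\sqrt N},
$$
and define $\Lambda^N_*$ in the same way.

From a cold start, the steps of a line near $\ell_*$ are not stationary. We control them by a last-exit bound, of the kind used for delay equations in [3, §5.1].

**Lemma 5.1.** *Assume* (HCold). *Let $Z_m$ be the successive values of $\ell(i)-i\mu$ along one half of a line $\ell\ge\ell_*$. Let $S$ be the sum of the increments that the stationary staircases would give at the same heights. Then $S$ is a centred random walk with variance $\sigma^2$ per step, and for $j<m$,*
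$$
|Z_m-Z_j|\le\max_{j\le p\le q\le m}|S_q-S_p|+G+C,
$$
*where $G$ is the largest $G_i$ over the bonds traversed.*

*Proof.* Each stationary staircase is independent of the height at which it is evaluated. This gives the claim about $S$.

If all increments of $Z$ and $S$ on $[j,m]$ agree, the bound is immediate. Otherwise, let the first and last exceptional steps start at $p$ and $q$. By (HCold), $Z_p$ and $Z_{q+1}$ are at most $G+C$. Therefore
$$
Z_j\le G+C+S_j-S_p,\qquad Z_m\le G+C+S_m-S_{q+1}.
$$
Both values are at least $-C$, and the bound follows. ∎

**Proposition 5.2.** *The family $(\Lambda^N_*,(\Lambda^N_z)_{z\in\mathcal D})$ converges in law, locally uniformly, to the corresponding family of the TSRM.*

*Proof.* Free lines are tight, with continuous limits, by Donsker's theorem. Under (HCold), we have $\max_{|i|\le N^2}G_i\le N^{1/5}$ with probability tending to one. Lemma 5.1 then gives the same tightness for all lines. Every subsequential limit is totally ordered by Lemma 3.1. In view of Lemma 2.1, we only need to identify the outward parts.

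Consider finitely many rescaled free lines running in the same direction. They are martingales in the filtration generated by successive bonds, and their squares at a fixed time are uniformly integrable. Their limits are therefore Brownian motions in a common filtration. The covariance of two steps tends to zero with the distance between the lines, so the limiting cross-variation is constant while the curves are apart. The difference of two limit curves is a martingale of constant sign, so it is absorbed at zero. These properties characterise coalescing Brownian motions.

In equilibrium, each half of $\ell_*$ is one of these free lines, and $\ell_z$ is the maximum of $\ell_*$ and a free line. This gives (F2).

From a cold start, with probability tending to one, an outward line is free until it comes within $N^{1/4}$ of $\ell_*$. Apply Proposition 4.1(2) at that label, with $n=\lfloor N^{3/4}\rfloor$. The limit is the free Brownian motion absorbed at zero, which again gives (F2).

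In both cases, the two half-lines use disjoint bonds and are independent. ∎

### 5.2 Convergence of the trajectory and of its moments

**Proposition 5.3.** *With $s=\sigma N^{3/2}t$,*
$$
\Big(\frac{I_s}{N},\ \frac{D_s(\lfloor yN\rfloor)}{\sigma\sqrt N}\Big)\Longrightarrow(\mathfrak X_t,\mathfrak L_t(y)).
$$

*Proof.* By Skorokhod's theorem, we may realise the chains and the TSRM on one probability space so that the convergence in Proposition 5.2 is almost sure. Adjoin the origin $o$ to $\mathcal D$, with $\ell_o=\ell_*$. Apart from $o$, we use only points above the initial profile.

*Step 1: merging.* Take $z=(x,h)$ and $z'=(x',h')$, a non-zero rational $y>x\vee x'$, and $\delta>0$. We claim that
$$
\mathbb P\big(\Lambda_z(y)=\Lambda_{z'}(y),\ \ell_z(i)\ne\ell_{z'}(i)\text{ for some }i\ge(y+\delta)N\big)\to0. \tag{5.1}
$$

Fix $\eta\in(0,\delta)$. If the limit curves agree at $y$, the discrete lines are eventually within $\eta\sqrt N$ of each other at label $\lfloor yN\rfloor$. The bonds to the right of this label are independent of the two heights. By Proposition 4.1(1), the free continuations merge within $\eta N$ steps, except with probability $C\sqrt\eta+o(1)$. Letting $\eta\to0$ proves (5.1) in equilibrium.

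From a cold start, the same argument applies on $\{\Lambda_z(y)>0\}$. Indeed, the probability that the lines come within $N^{1/4}$ of $\ell_*$ during these steps vanishes as $N\to\infty$ and then $\eta\to0$. If the common value is zero, then $y>0$ almost surely by (F3), and Proposition 4.1(2) applies to both lines. This proves (5.1). Its mirror image holds as well.

*Step 2: visiting times.* Let $\sigma N^{3/2}T^N(z)$ be the time at which the configuration equals $\ell_z$. The function $\Lambda_z-\Lambda_*$ has compact support. By Lemma 3.1, and (5.1) with $z'=o$,
$$
T^N(z)=\int(\Lambda^N_z-\Lambda^N_*)\,dy\longrightarrow T(z)\qquad\text{in probability}.
$$

*Step 3: intermediate times.* Fix $t_0,\varepsilon>0$. Since $T(\mathcal D)$ is dense, there is a deterministic finite set of points with the following property, which holds with probability at least $1-\varepsilon$. The set contains points $z_j=(x_j,h_j)$, with $z_0=o$, such that
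$$
0=T(z_0)<T(z_1)<\dots<T(z_m),\qquad T(z_m)>t_0,
$$
and on each resulting time interval $\mathfrak X$ and $\mathfrak L$ oscillate by less than $\varepsilon$, the latter in supremum norm.

The curves $\Lambda_{z_j}$ and $\Lambda_{z_{j+1}}$ then agree outside $(x_j-\varepsilon,x_j+\varepsilon)$. By Step 1, outside an event of vanishing probability, their discrete counterparts agree at all labels $i$ with $|i/N-x_j|\ge2\varepsilon$. An active particle always moves. Hence $|I/N-x_j|<2\varepsilon$ between the two visiting times.

During the same period, the rescaled displacements lie between $\Lambda^N_{z_j}-\Lambda^N_*$ and $\Lambda^N_{z_{j+1}}-\Lambda^N_*$. By Step 2, both coordinates are therefore within $C\varepsilon$ of their limits on $[0,t_0]$, with probability at least $1-\varepsilon-o(1)$. ∎

**Lemma 5.4.** *Let $R_s=\sup_{u\le s}|I_u|$. For all sufficiently large $s$ and all $m\ge1$,*
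$$
\mathbb P(R_s\ge ms^{2/3})\le Ce^{-cm}.
$$

*Proof.* We treat positive labels; negative ones are analogous. Put $N=\lceil s^{2/3}\rceil$. Let $V_j$ be the total displacement of the particles with labels in $[jN,(j+1)N)$ when the activity first reaches $(j+1)N$.

At that moment the displacement of particle $(j+1)N$ is zero. The displacements in the block are obtained from it recursively through the maps $\Psi_i$. Thus $V_j$ depends only on the initial gaps and the subsequent randomness of the bonds in its own block. Hence the $V_j$ are independent.

The TSRM is continuous and almost surely exceeds level $1$, so it spends a positive time crossing $[\frac13,\frac23]$. By Proposition 5.3, there is $\delta>0$ with $\mathbb P(V_0\ge\delta N^{3/2})\ge\frac12$ for large $N$. After decreasing $\delta$, the same holds for every block. For the cold lifted TASEP, this uses that the initial configuration was allowed to depend on $N$.

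If the activity reaches $mN$ by time $s\le N^{3/2}$, then at most $1/\delta$ of the first $m$ blocks have $V_j\ge\delta N^{3/2}$. This has probability at most $Ce^{-cm}$. ∎

*Proof of Theorem 1.2.* Use §3.3 and take $N=(n/\sigma)^{2/3}$ in Proposition 5.3. Lemma 5.4 gives uniform integrability of all powers of the rescaled label. ∎

*Proof of Theorem 1.1.* It remains to compare the two clocks. From now on, $I_n$ and $D_n$ again refer to steps of the lifted TASEP.

Let $M_n$ be the number of particle moves and $Q_n$ the number of pullbacks during the first $n$ steps. The label increases at each blocked step and decreases at each pullback, so
$$
M_n=n-Q_n-I_n .
$$
Let $s_n$ be the corresponding time of the staircase chain in §3.2. Heights have fractional part $\frac12$ to the left of the active label and $0$ to its right. Therefore $|s_n-M_n|\le|I_n|/2+1$, and in particular $s_n\le2n+1$.

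Fix $t_0>0$. Proposition 5.3 now gives $\max_{m\le nt_0}|I_m|=o(n)$ in probability. Since $Q$ is a Bernoulli($\rho$) random walk,
$$
\sup_{t\le t_0}\big|s_{\lfloor nt\rfloor}/n-(1-\rho)t\big|\to0\qquad\text{in probability}.
$$
Apply Proposition 5.3 with $\sigma N^{3/2}=(1-\rho)n$. By (3.1), this means $N=\rho\kappa n^{2/3}$ and $\sigma\sqrt N=\kappa^2n^{1/3}$.

The initial positions satisfy $x_i(0)/i\to1/\rho$, and the displacements are of order $n^{1/3}$. Hence, uniformly in $m\le nt_0$,
$$
P_m=x_{I_m}(0)+D_m(I_m)=I_m/\rho+o(n^{2/3})\qquad\text{in probability}.
$$
This proves the stated convergence.

Finally, put $R=\max_{m\le n}|I_m|$. Particle $R+1$ has not moved by step $n$, so $x_{-R}(0)\le P_n\le x_{R+1}(0)$. The variable $\sup_{i\ne0}|x_i(0)/i|$ has moments of all orders. Lemma 5.4 and the Cauchy–Schwarz inequality therefore bound all moments of $P_n/n^{2/3}$ uniformly in $n$, and these moments converge. ∎
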